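# The pass complexity of linear programming and linear classification: √d·log(1/ε) iterations are necessary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sub-sampled Newton methods aim to fit a model to $n\gg d$ data points in few passes, keeping only a summary of size polynomial in $d$. We determine how many passes any algorithm with such a summary needs. For linear classification with margin $\rho$ in dimension $d$, the answer is
$$\min\{\rho^{-2/3},\ \sqrt d\,\log(1/\rho),\ d\}$$
up to a factor $d^{o(1)}$, for every $\rho$. The three terms are attained by known methods: accelerated trust-region Newton, the Lee–Sidford interior-point method, and Clarkson's sampling algorithm. We prove the matching lower bound. It is unconditional and allows randomization, unlimited computation and any polynomial amount of memory. As consequences, the $\sqrt d\log(1/\varepsilon)$ iteration count of interior-point methods is essentially optimal in this model, and no sampling or sketching scheme of polynomial size solves logistic regression in a polylogarithmic number of passes.

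## 1. Introduction

Roosta-Khorasani and Mahoney [RM16] showed that Newton's method with sub-sampled derivatives converges locally at a rate independent of the problem. Their examples are generalized linear models and support vector machines with $n\gg d$. The goal behind this line of work is a method that compresses the data to a size independent of $n$ and needs only a few iterations, even on ill-conditioned problems.

For least squares this goal is achievable. For linear programming, the best high-accuracy bound has remained $\tilde O(\sqrt d\log(1/\varepsilon))$ iterations since Lee and Sidford [LS14]. We show that this cost comes from the problem itself.

### 1.1 Results

The data are rational vectors $a_1,\dots,a_n\in\mathbb R^d$ with $\|a_i\|_2\le1$. Class labels are absorbed into their signs. The data are *separable* if some $x$ has $\langle a_i,x\rangle>0$ for all $i$. They have *margin* $\rho$ if some unit vector $x$ has $\langle a_i,x\rangle\ge\rho$ for all $i$.

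The problem $\mathrm{Sep}(d,\rho)$ is to distinguish data with margin $\rho$ from non-separable data. Put
$$\Pi(d,\rho)=\min\{\rho^{-2/3},\ \sqrt d\,\log(1/\rho),\ d\}.$$

Our lower bound holds even when the rows $a_i$ are split between just two parties, Alice and Bob, who have shared randomness and unlimited memory and computation. A *round* is one message.

**Theorem 1.** For every $\eta\in(0,1)$ there is $c_0=c_0(\eta)\ge 1$ with the following property. Let $C\ge1$, let $d\ge d_0(\eta,C)$, and let $0<\rho\le1/2$. Every randomized protocol that solves $\mathrm{Sep}(d,\rho)$ with error at most $1/4$ and communicates at most $d^C$ bits uses at least
$$d^{-\eta}\,\Pi(d,\rho)$$
rounds. This holds already for instances with $n\le d^{c_0C}$ rows whose entries have at most $d$ bits.

The theorem applies to two standard kinds of algorithm.

* A *streaming algorithm* scans the rows repeatedly in a fixed order, with bounded memory.
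* An *aggregation method* keeps an unbounded private state for each row, such as a slack, a dual variable and a weight. In each iteration a central solver broadcasts a message. Each row then updates its state and emits a vector of fixed-point numbers. The solver receives coordinatewise sums, minima or maxima of these vectors.

One aggregation can form $A^\top DA$ and $A^\top g$ for any diagonal $D$ and vector $g$ computed row by row. The second model therefore includes Newton's method with any sample size, reweighted least squares, and the usual primal and primal–dual interior-point methods.

**Corollary 2.** With the quantifiers of Theorem 1 and a larger $c_0$:

1. A streaming algorithm with $d^C$ bits of memory needs $d^{-\eta}\Pi(d,\rho)$ passes to solve $\mathrm{Sep}(d,\rho)$.
2. An aggregation method whose broadcasts and partial aggregates have at most $d^C$ bits needs $d^{-\eta}\Pi(d,\rho)$ iterations.

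The same bounds hold for finding a separator of data with margin $\rho$.

To read this as a statement about linear programming, consider
$$\max\ \theta\quad\text{subject to}\quad \langle a_i,x\rangle\ge\theta\ \ (i\le n),\qquad \|x\|_\infty\le1,\qquad\theta\ge-2. \tag{1}$$
The feasible region has diameter $O(\sqrt d)$ and contains the ball of radius $1/2$ around $(0,-1)$. Its value is at least $\rho$ for data with margin $\rho$, and is $0$ for non-separable data. So solving (1) to additive error $\varepsilon$ takes $d^{1/2-o(1)}\log(1/\varepsilon)$ iterations throughout the range $2^{-\sqrt d}\le\varepsilon\le1/d$. Both factors of the interior-point bound are necessary, and they multiply.

**Corollary 3.** Let $\phi(t)$ be the logistic loss $\ln(1+\exp(-t))$, the hinge loss $(1-t)_+$, or the squared hinge loss $(1-t)_+^2$. Let
$$F(x)=\frac1n\sum_{i=1}^n\phi(\langle a_i,x\rangle)+\frac\mu2\|x\|^2.$$
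With the quantifiers of Corollary 2, let $0<\mu\le d^{-6c_0C}$. On instances with $n\le d^{c_0C}$, finding $x$ with $F(x)\le\min F+1/(4n)$ requires
$$d^{-\eta}\min\{\sqrt d\,\log(1/\mu),\ d\}$$
passes or iterations.

Thus the problem-independent local rates of [RM16] have no global counterpart. Nearly $\sqrt d$ iterations are needed even when $n$, the condition number and the inverse accuracy are all polynomial in $d$.

### 1.2 Previous results

**Upper bounds.** Each method below stores $\mathrm{poly}(d,\log n)$ numbers. Section 6 explains how they apply to $\mathrm{Sep}(d,\rho)$.

| Passes | Method |
|---|---|
| $\tilde O(\rho^{-2/3})$ | Accelerated ball-constrained Newton, Carmon et al. [C+20] |
| $\tilde O(\sqrt d\log(1/\rho))$ | Lee and Sidford [LS14], streaming version by Liu et al. [L+23] |
| $O(d\log n)$ | Clarkson [Cl95], streaming version by Assadi, Karpov and Zhang [AKZ19] |

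**Lower bounds for unrestricted algorithms.** Following Chan and Chen [CC07], Assadi, Karpov and Zhang [AKZ19] proved that $r$-round protocols for two-dimensional linear programming need $n^{\Omega(1/r)}$ bits. This forces at most logarithmically many rounds. Dagan, Kur and Shamir [DKS19] proved an $\Omega(d^2)$ memory bound for finding a separator in one pass. To my knowledge, no pass lower bound polynomial in $d$ had been proved for these problems against arbitrary polynomial memory.

**Lower bounds for restricted algorithms.** Iteration lower bounds for interior-point methods [TY96, DNT08, AGV22] concern methods that follow a central path or use prescribed steps. Carmon et al. [C+20] proved that the exponent $2/3$ is optimal given only a local oracle. Arjevani and Shamir [AS17] bounded second-order finite-sum methods that combine a limited number of Hessians. The recent tight dimension-free bounds for second-order finite sums [TK26, N26] assume span or zero-respecting conditions and concern general smooth components. Theorem 1 concerns explicit linear data and does not restrict how iterates are formed.

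**Scope.** The hard instances have $n$ equal to a large polynomial in $d$, so we do not exclude iteration bounds such as $n^{1/3}$. The row order is worst-case, and we do not bound algorithms with unrestricted random access. Memory is counted in bits, which permits any $\mathrm{poly}(d)$-bit precision.

### 1.3 Idea of the proof

We encode pointer chasing by linear inequalities. A unit of mass sits on the current pointer, and inequalities force it onto the next pointer. There are many more pointers than dimensions, so pointers are represented by nearly disjoint sets of coordinates in a *register*. If these sets overlap in a fraction $\gamma$, misplaced mass in a register can dislodge $\gamma$ times as much correct mass.

With one register per step, a chain of $T$ steps needs $\gamma\approx1/T$. This costs about $T^2$ coordinates per register and gives only $T\approx d^{1/3}$. Two further ideas give the tight bound.

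* **Lanes (Section 3).** Each step gets $T$ small registers, called lanes. A recursive code lets misplaced mass share the correct lane only $O(1)$ times in $T$ steps. An *epoch* of $T$ steps then uses about $T^2$ variables and at most doubles the incoming error.
* **Scales (Section 4).** An epoch has only about $T$ nonzero variables. We store up to $T$ epochs in the same $T^2$ or so coordinates, at geometrically decreasing magnitudes. Each further epoch costs $O(\log d)$ bits of precision and no further dimension.

The ingredients draw on Reed–Solomon superimposed codes [KS64], tree codes [Sc96], count-min hashing [CM05] and the lifting $x\mapsto(x,x^2)$. We prove every property of them that we use.

## 2. Pointer chasing and the reduction

In $K$-step pointer chasing, Alice and Bob hold maps $f_A,f_B:[N]\to[N]$. Put $f_t=f_A$ for odd $t$ and $f_t=f_B$ for even $t$. Let $v_0=1$ and $v_t=f_t(v_{t-1})$. The task is to output the parity of $v_K$. The lower bound relies on one cited theorem.

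**Theorem 4** (Mao, Yang and Zhang [MYZ24], sharpening [NW91, Ye20]). Every randomized $(K-1)$-round protocol for this problem in which Alice speaks first and the error is at most $1/3$ communicates $\Omega(N/K+K)$ bits.

It is proved for uniformly random inputs, so it holds with shared randomness.

Fix integers $J,k\ge1$. Through Section 4, $q$ is a prime that is sufficiently large in terms of $J,k$, and $O(\cdot)$ hides constants depending only on $J,k$. Put
$$T=q^J,\qquad N=q^k,\qquad K=\Lambda T-1,$$
where $\Lambda$ is an integer with $1\le\Lambda\le T$.

**Proposition 5.** Using shared randomness and no communication, Alice and Bob can turn a $K$-step pointer-chasing instance on $[N]$ into rows of norm at most $1$ with the following properties.

1. The dimension is at most $q^{2J+4}$. There are at most $q^{(J+1)(k+2J+4)}$ rows, and their entries have $O(\Lambda\log q)$ bits.
2. If $v_K$ is even, the rows have margin
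$$\rho_\Lambda:=q^{-(3J/2+6)-(12J+24)(\Lambda-1)}.$$
3. If $v_K$ is odd, the rows are non-separable with probability $1-O(1/q)$.

## 3. A stable encoding of pointer chasing

Set
$$D=k(J+1),\qquad \gamma=\frac1{q(2D)^J},$$
and choose a prime $Q\in[2D/\gamma,\,4D/\gamma]$. Then $q<Q=O(q)$. Identify $[N]$ with the strings of $k$ digits from $\{0,\dots,q-1\}$.

### 3.1 Intervals, labels and lanes

**Intervals.** For $0\le j\le J$, partition the times $\{0,\dots,K\}$ into consecutive *depth-$j$ intervals* of length $q^{J-j}$. The depth-$0$ intervals are the *epochs*, numbered $e=0,\dots,\Lambda-1$. The depth-$J$ intervals are single times. An interval $I$ of depth less than $J$ has children $I_0,\dots,I_{q-1}$. Write $s(I)$ for the first time in $I$.

**Labels.** A *label* of a depth-$j$ interval $I$ is any $\lambda=(u_0,\dots,u_j)\in[N]^{j+1}$. The *true label* is the one in which each $u_i$ is the pointer at the first time of the depth-$i$ interval containing $I$.

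A label has at most $D$ digits. Reading them as coefficients gives a polynomial $g_\lambda$ over $\mathbb F_q$ and a polynomial $G_\lambda$ over $\mathbb F_Q$, both of degree less than $D$. For two distinct labels of the same length, the corresponding polynomials agree at fewer than $D$ points.

We need two operations on labels.

* For a label $\lambda$ of $I$, let $\bar\lambda$ be the label of the time $s(I)$ obtained by repeating the last entry of $\lambda$ up to length $J+1$.
* For a label $\sigma=(u_0,\dots,u_J)$ of a time $t<K$, let $j$ be the least depth at which $t+1$ begins an interval. Define the label $\sigma^+$ of $t+1$ by keeping $u_0,\dots,u_{j-1}$ and replacing every later entry by $f_{t+1}(u_J)$.

Both operations send true labels to true labels.

**Lanes.** For $I$ of depth $j$, define the *lane* $b(I,\lambda)\in\mathbb F_q^j$ recursively. It is the empty string for an epoch, and
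$$b(I_i,(\lambda,u))=\big(b(I,\lambda),\ g_\lambda(i)\big).$$
The *true lane* of $I$ is the lane of its true label. The true lane of a subinterval of $I$ extends the true lane of $I$.

### 3.2 The virtual system

There are two kinds of *virtual variable*:

* $p(I,b)$, for every interval $I$ of depth $j$ and every $b\in\mathbb F_q^j$;
* $y(t,b,\xi,\xi')$, for every time $t$, every $b\in\mathbb F_q^J$ and all $\xi,\xi'\in\mathbb F_Q$.

Each epoch has $O(q^2T^2)$ virtual variables. Define the linear forms
$$P(I,\lambda)=p\big(I,b(I,\lambda)\big),\qquad m(t,\sigma)=\frac1Q\sum_{\xi\in\mathbb F_Q}y\big(t,b(t,\sigma),\xi,G_\sigma(\xi)\big),$$
and put $m(I,\lambda)=m(s(I),\bar\lambda)$. Think of $P$ as all the mass in a lane, and of $m$ as the mass carrying a given label.

The *virtual system* consists of the following inequalities, for all applicable intervals, times and labels.

* **(V1)** Every variable is at most $1$.
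* **(V2)** $m(I,\lambda)\le P(I,\lambda)$.
* **(V3)** For $t<K$,
$$m(t+1,\sigma^+)\ge m(t,\sigma)-\gamma\big[P(t,\sigma)-m(t,\sigma)\big].$$
* **(V4)** For $I$ of depth less than $J$,
$$\sum_{i=0}^{q-1}\Big[p\big(I_i,(b(I,\lambda),g_\lambda(i))\big)-m(I,\lambda)\Big]\le D\big[P(I,\lambda)-m(I,\lambda)\big].$$
* **(V5)** $m(0,(v_0,\dots,v_0))\ge1$.
* **(V6)** $m(K,\sigma)\le1/2$ whenever the last entry of $\sigma$ is odd.

Only (V3) depends on the input, and each instance of it depends on one player's map. Every inequality involves at most $3Q$ variables, and its coefficients have $\ell_1$ norm at most $2q$.

A variable is *true* if it occurs in $P(I,\lambda)$ or $m(I,\lambda)$ for a true label $\lambda$. Every epoch has exactly
$$S=QT+\sum_{j=0}^Jq^j=O(qT)$$
true variables. The *honest assignment* gives a variable $w$ the value $w^*=1$ if it is true and $w^*=0$ otherwise.

**Lemma 6 (completeness).** If $v_K$ is even, the honest assignment satisfies the virtual system.

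*Proof.* (V1) and (V5) are immediate. For the others, consider the label indexing the inequality.

*The label is true.* All masses in (V2)–(V4) equal $1$, so these hold with equality. There is no inequality (V6) for this label, because $v_K$ is even.

*Its lane is not true.* Then no extension of that lane is true. Both sides of (V2) and (V4), the right side of (V3) and the left side of (V6) vanish.

*The label is not true, but its lane is.* Then $P=1$, which gives (V2). For a label $\sigma$ of a time $t$, the polynomial $G_\sigma$ agrees with the true one at fewer than $D$ points. Hence $m(t,\sigma)\le D/Q\le\gamma/2$. This gives (V6), and it bounds the right side of (V3) by $(1+\gamma)\gamma/2-\gamma\le0$.

In (V4), $g_\lambda$ agrees with the true polynomial at fewer than $D$ points, so the $p$-terms sum to at most $D$. Since $q\ge D$, the left side is at most $D-q\,m(I,\lambda)\le D[1-m(I,\lambda)]$. ∎

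### 3.3 Stability

Call an inequality *critical* if it is (V1) for a true variable, or one of (V2)–(V6) for a true label. There are $O(\Lambda S)$ critical inequalities, and they involve only true variables. The *epoch of an inequality* is the largest epoch among its variables.

**Lemma 7 (stability).** There is $\Gamma=O(qT)$ with the following property. Let $B\ge4$ and $\tau>0$. Suppose real values are assigned to the true variables so that, for every $e$, each critical inequality of epoch $e$ is violated by at most $\tau B^e$. Then each true variable of epoch $e$ has value at least $1-\Gamma\tau B^e$.

*Proof.* Write $m_t$ and $P_I$ for the values of the forms at true labels. Fix an epoch $e$ and put $\nu=\tau B^e$.

For a time $t$ in this epoch, let $\Delta_t=(m_t-m_{t+1})_+$, except that $\Delta_t=0$ at the last time of the epoch. For an interval $I$ in the epoch, define
$$\Delta_I=\sum_{t\in I}\Delta_t,\qquad H_I=P_I-m_{s(I)}+\nu.$$
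By (V2), $H_I\ge0$. We claim that
$$\Delta_I\le\gamma(2D)^hH_I+(3q)^h\nu\qquad\text{whenever }|I|=q^h. \tag{2}$$

For $h=0$ this follows from (V3) and $H_I\ge0$.

Now let $|I|=q^{h+1}$ with $h\le J-1$. For each child we have $m_{s(I)}-m_{s(I_i)}\le\Delta_I$. Together with (V4), this gives
$$\begin{aligned}\sum_iH_{I_i}&=\sum_i\big(P_{I_i}-m_{s(I)}\big)+\sum_i\big(m_{s(I)}-m_{s(I_i)}\big)+q\nu\\&\le D(H_I-\nu)+\nu+q\Delta_I+q\nu\\&\le DH_I+q\Delta_I+q\nu.\end{aligned}$$
Put $\beta=\gamma(2D)^h$, so that $q\beta\le1/2$. Summing the induction hypothesis over the children gives
$$\Delta_I\le\beta DH_I+\tfrac12\Delta_I+\tfrac12\nu+q(3q)^h\nu.$$
Hence $\Delta_I\le2D\beta H_I+(3q)^{h+1}\nu$, which proves (2).

Let $\theta_e=(1-m_{eT})_+$ be the deficit at the start of the epoch. When $I$ is the whole epoch, (V1) gives $H_I\le\theta_e+2\nu$. Since $\gamma(2D)^J=1/q$, inequality (2) yields
$$1-m_t\le(1+1/q)\,\theta_e+(3^JT+1)\,\nu\qquad\text{for every $t$ in epoch $e$}. \tag{3}$$

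If $t<K$ is the last time of the epoch, then (V3) and (V1) give
$$1-m_{t+1}\le(1+\gamma)(1-m_t)+\gamma\nu+B\nu.$$
As $(1+\gamma)(1+1/q)\le2$, we obtain $\theta_{e+1}\le2\theta_e+O(T)\,\tau B^{e+1}$. By (V5), $\theta_0\le\tau$. Since $B\ge4$, summing a geometric series gives $\theta_e=O(T)\,\tau B^e$. By (3), $m_t\ge1-O(T)\,\nu$ throughout epoch $e$.

By (V2), a bound of the same form holds for each $P_I$. Finally, $m_t$ is an average of $Q$ variables, each at most $1+\nu$. Each of them is therefore at least $1-O(QT)\,\nu$. ∎

## 4. Storing all epochs in the same coordinates

The virtual system has about $\Lambda q^2T^2$ variables. We now remove the factor $\Lambda$. Set
$$M=q^3T^2,\qquad R=2J+2,\qquad\delta=q^{-6}T^{-3},\qquad B=\delta^{-2}.$$

### 4.1 Hashing

Take $R$ *tables*, each with $M$ *cells* indexed by $\mathbb Z_M$. Number the virtual variables within each epoch by distinct elements of $\mathbb Z_M$. Using shared randomness, choose independent uniform shifts $\omega_{e,r}\in\mathbb Z_M$ for every epoch $e$ and table $r$. In table $r$, variable number $i$ of epoch $e$ is placed in cell $i+\omega_{e,r}$. Two variables of the same epoch never share a cell.

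A true variable is *clean* in table $r$ if no other true variable shares its cell there. Call the shifts *good* if both of the following hold.

* **(G1)** For every critical inequality, there is a table in which all its variables are clean.
* **(G2)** No cell contains more than $R$ true variables.

Applied to (V1), condition (G1) says in particular that every true variable is clean in some table.

**Lemma 8.** For every input, the shifts are good with probability $1-O(1/q)$.

*Proof.* Variables from different epochs collide in a given table with probability $1/M$. So a given critical inequality has an unclean variable in a given table with probability at most $3Q\Lambda S/M=O(1/q)$. The tables are independent, and there are $O(q^{2J+1})$ critical inequalities. Hence (G1) fails with probability $O(q^{2J+1-R})=O(1/q)$.

Each epoch independently places a true variable in a given cell with probability $S/M$. The cell therefore receives more than $R$ true variables with probability at most $(\Lambda S/M)^{R+1}=O(q^{-4J-6})$. There are $O(q^{2J+3})$ cells, so a union bound handles (G2). ∎

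### 4.2 The physical system

Each cell $c$ has two real variables $x_c$ and $z_c$. Let $w$ be a virtual variable of epoch $e=e(w)$, and let $c$ be its cell in table $r$. Define the affine forms
$$X_r(w)=\delta^{-e}x_c,\qquad E_r(w)=\delta^{-2e}z_c-2\delta^{-e}x_c+1,\qquad Y_r(w)=X_r(w)-4\delta E_r(w).$$
The forms $X_r(w)$ and $Y_r(w)$ serve as upper and lower readings of $w$.

The *physical system* consists of the following inequalities in $(x,z)$.

* **(P1)** For every virtual inequality, written as $\alpha_0+\sum_w\alpha_ww\ge0$, and every table $r$,
$$\alpha_0+\sum_{\alpha_w>0}\alpha_wX_r(w)+\sum_{\alpha_w<0}\alpha_wY_r(w)\ge0.$$
* **(P2)** $X_r(w)\ge Y_{r'}(w)$ for all $w,r,r'$.
* **(P3)** For every cell $c$, every set $W$ of at most $R$ virtual variables placed in $c$ (including $W=\emptyset$), and every choice of tables $(r_w)_{w\in W}$,
$$z_c\ge\sum_{w\in W}\delta^{2e(w)}Y_{r_w}(w).$$
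* **(P4)** $\displaystyle\frac1{RM}\sum_cz_c\le\frac SM\sum_{e=0}^{\Lambda-1}\delta^{2e}$.

Writing down this system does not require knowing which variables are true. Each inequality still depends on at most one player's map.

Define the honest physical point by
$$x_c^*=\max_w\delta^{e(w)},\qquad z_c^*=\sum_w\delta^{2e(w)},$$
where $w$ ranges over the true variables in cell $c$. Both values are $0$ if there are none.

**Lemma 9 (completeness).** If $v_K$ is even, then $(x^*,z^*)$ satisfies the physical system, for any shifts. Moreover $\|(x^*,z^*)\|_2=O(\sqrt S)$.

*Proof.* We first show that at this point
$$Y_r(w)\le w^*\le X_r(w)\qquad\text{for all }w,r. \tag{4}$$
The right inequality follows from the definition of $x^*$.

For the left inequality, write $X=X_r(w)$ and $Y=Y_r(w)$. Since $z_c^*\ge(x_c^*)^2$, we have
$$Y\le X-4\delta(X-1)^2.$$
The number $X$ is zero or an integer power of $\delta$, so there are three cases.

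* If $X=1$, the cell contains a true variable of epoch $e(w)$, which must be $w$ itself. Thus $Y\le1=w^*$.
* If $X\le\delta$, then $Y\le\delta-4\delta(1-\delta)^2\le0$.
* If $X\ge1/\delta$, then $(X-1)^2\ge X^2/4$, so $Y\le X-\delta X^2\le0$.

This proves (4). Now (P1) follows from (4) and Lemma 6, while (P2) and (P3) follow from (4) directly. Each true variable occupies exactly $R$ cells, so (P4) holds with equality.

In each table, both $x^*$ and $z^*$ are nonnegative and bounded entrywise by $\sum_e\delta^e\chi_e$, where each $\chi_e$ is the indicator vector of $S$ cells. This gives the norm bound. ∎

For soundness, the danger is that a solution inflates some $z_c$. This lowers the reading $Y$ and switches inequalities off. The budget (P4) prevents it, because (P3) forces almost the whole budget to be spent where it belongs.

**Lemma 10 (soundness).** Suppose $v_K$ is odd and the shifts are good. Then every $(x,z)$ violates some physical inequality by more than
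$$\varepsilon_0:=q^{-3}\,T^{-1}B^{-(\Lambda-1)}.$$

*Proof.* Suppose all violations are at most $\varepsilon_0$. Call $(w,r)$ a *clean pair* if $w$ is true and clean in table $r$. Define
$$\Theta=\max_{(w,r)\text{ clean}}\delta^{2e(w)}\big(E_r(w)\big)_+,\qquad\psi=4\delta\Theta+\varepsilon_0.$$
For each true $w$, fix a table $r(w)$ in which it is clean, and put $\hat w=X_{r(w)}(w)$.

*Step 1: clean readings agree.* Let $(w,r)$ be a clean pair and let $e=e(w)$. Then $X_r(w)-Y_r(w)\le4\delta\Theta B^e$, and the same bound holds in table $r(w)$. Applying (P2) in both directions between $r$ and $r(w)$ gives
$$|X_r(w)-\hat w|\le\psi B^e,\qquad Y_r(w)\ge\hat w-2\psi B^e. \tag{5}$$

*Step 2: clean readings are not much below $1$.* Take a critical inequality of epoch $e$. Use its copy (P1) in a table supplied by (G1). By (5), the values $\hat w$ violate the virtual inequality by at most
$$\varepsilon_0+2q\cdot2\psi B^e\le5q\psi B^e.$$
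Apply Lemma 7 with $\tau=5q\psi$, and then (5) again. With $\Gamma'=5q\Gamma+2=O(q^2T)$, every clean pair satisfies
$$\hat w,\ X_r(w),\ Y_r(w)\ \ge\ 1-\Gamma'\psi B^{e(w)}. \tag{6}$$

*Step 3: the budget is used up.* For a cell $c$, apply (P3) with $W$ the set of true variables in $c$ and with $r_w=r(w)$. This is allowed by (G2). By (6),
$$z_c\ge z_c^*-R\Gamma'\psi-\varepsilon_0\ge z_c^*-2R\Gamma'\psi.$$
On the other hand, (P4) gives $\sum_c(z_c-z_c^*)\le RM\varepsilon_0$. Subtracting the lower bounds for all other cells, we get
$$z_c-z_c^*\le3R^2M\Gamma'\psi\qquad\text{for every cell }c. \tag{7}$$

*Step 4: bounding $\psi$.* Let $(w,r)$ be a clean pair with epoch $e$ and cell $c$. Then $z_c^*=\delta^{2e}$. By (6) and (7),
$$\delta^{2e}E_r(w)=(z_c-z_c^*)+2\delta^{2e}\big(1-X_r(w)\big)\le5R^2M\Gamma'\psi.$$
Thus $\Theta\le O(q^5T^3)\,\psi$. By the choice of $\delta$, we have $4\delta\Theta\le\psi/2$ for large $q$. Hence $\psi\le2\varepsilon_0$.

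*Step 5: the contradiction.* Let $\sigma$ be the true label of time $K$, and evaluate $m(K,\sigma)$ at the values $\hat w$. By (6),
$$m(K,\sigma)\ge1-2\Gamma'\varepsilon_0B^{\Lambda-1}=1-O(1/q).$$
Since $v_K$ is odd, (V6) for $\sigma$ is a critical inequality. By Step 2,
$$m(K,\sigma)\le\tfrac12+10q\varepsilon_0B^{\Lambda-1}=\tfrac12+O(1/q).$$
These bounds are incompatible for large $q$. ∎

### 4.3 Proof of Proposition 5

Write each physical inequality as $\beta_0+\langle\beta,(x,z)\rangle\ge0$. Inspection of (P1)–(P4) gives $|\beta_0|+\|\beta\|_1=O(qB^{\Lambda-1})$. Associate with the inequality the row
$$a=\frac{(\beta_0+\varepsilon_0,\ \beta)}{q^2B^{\Lambda-1}},$$
which has norm at most $1$. Add the row $(1,0,\dots,0)$. Bob generates the rows that depend on $f_B$, and Alice generates the rest.

*Size.* The dimension is $2RM+1\le q^{2J+4}$. Families (P1) and (P2) have $O(T^2N^{J+1}+q^2T^3)$ members. Family (P3) has at most $RM(\Lambda R+1)^R=O(q^{2J^2+4J+3})$ members. The total is at most $q^{(J+1)(k+2J+4)}$. All entries are rationals with $O(\Lambda\log q)$ bits.

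*Even case.* By Lemma 9, the vector $(1,x^*,z^*)$ has inner product at least $\varepsilon_0q^{-2}B^{-(\Lambda-1)}$ with every row. Its norm is $O(\sqrt{qT})\le q\sqrt T$. The margin is therefore at least
$$q^{-6}\,T^{-3/2}B^{-2(\Lambda-1)}=\rho_\Lambda.$$

*Odd case.* Suppose $(x_0,x,z)$ separates the rows. The added row forces $x_0>0$. Then $(x,z)/x_0$ violates each physical inequality by less than $\varepsilon_0$. By Lemma 10 the shifts are not good, and by Lemma 8 this has probability $O(1/q)$. ∎

## 5. Proof of Theorem 1

Write $\Pi=\Pi(d,\rho)$. At least one message is always needed, so assume $\Pi>d^\eta$. In particular $\rho^{-2/3}>d^\eta$. Set
$$J=\lceil4/\eta\rceil,\qquad k=\Big\lceil\frac{(C+3)(2J+4)}\eta\Big\rceil,\qquad q_0=\min\big\{d^{1/(2J+4)},\ \rho^{-1/(3J/2+6)}\big\}.$$
Then $q_0\ge d^{\eta/(2J+4)}$. Choose a prime $q\in[q_0/2,q_0]$. For large $d$ it is large enough for Proposition 5, and $N=q^k\ge d^{C+2}$.

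By the choice of $q_0$, we have $q^{2J+4}\le d$ and $\rho_1\ge\rho$. Let $\Lambda$ be the largest integer in $[1,T]$ with $\rho_\Lambda\ge\rho$. Either $\Lambda=T$, or $\rho_{\Lambda+1}<\rho$ and hence $\Lambda=\Omega(\log(1/\rho)/\log d)$.

We claim that
$$\Lambda T=\Omega\big(d^{-4/(J+4)}\,\Pi\big). \tag{8}$$

If $q_0=\rho^{-1/(3J/2+6)}$, then
$$T=\Omega\big((\rho^{-2/3})^{J/(J+4)}\big)=\Omega\big(\Pi^{1-4/(J+4)}\big),$$
and (8) follows from $\Pi\le d$.

If $q_0=d^{1/(2J+4)}$, then $T=\Omega(d^{1/2-1/(J+2)})$. Therefore
$$\Lambda T=\Omega\Big(\min\Big\{T^2,\ \frac{T\log(1/\rho)}{\log d}\Big\}\Big)=\Omega\big(d^{-2/(J+2)}\,\Pi\big),$$
which again gives (8).

Since $4/(J+4)<\eta$ and $d^{-\eta}\Pi>1$, inequality (8) implies $K-3\ge d^{-\eta}\Pi$ for large $d$.

Apply Proposition 5 and pad the rows with zeros to dimension $d$. The number of rows is at most $d^{(k+2J+4)/2}\le d^{c_0C}$, where $c_0=O(\eta^{-2})$ with an absolute constant. Since $\Lambda\le T\le\sqrt d$, the entries have at most $d$ bits.

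Suppose a protocol solved $\mathrm{Sep}(d,\rho)$ on these instances with fewer than $d^{-\eta}\Pi$ rounds and at most $d^C$ bits. Add an initial message from Alice, and a final message announcing the answer. The result is a protocol for $K$-step pointer chasing with at most $K-1$ rounds, $O(d^C)$ bits, and error at most $1/4+O(1/q)\le1/3$.

But $K\le T^2\le d$, so Theorem 4 requires $\Omega(N/K)=\Omega(d^{C+1})$ bits. This is a contradiction for large $d$. ∎

## 6. Corollaries and tightness

**Proof of Corollary 2.** Suppose the algorithm uses $p$ passes or iterations. We may assume $1\le p\le d$.

To simulate a pass, Alice runs the algorithm on her rows and sends its memory to Bob. He continues on his rows and sends the memory back. To simulate an aggregation iteration, Alice acts as the solver. She sends the broadcast to Bob, who returns the aggregate of his rows.

If the algorithm searches for a separator, stop it at its resource bounds and check its output with two more messages. A non-separable instance never passes this check.

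In all cases we get a protocol with at most $2p+2$ rounds and $d^{C+2}$ bits. Theorem 1 with parameters $\eta/2$ and $C+2$ gives $2p+2\ge d^{-\eta/2}\Pi$. Hence $p\ge d^{-\eta}\Pi$ for large $d$. ∎

**Proof of Corollary 3.** Take $c_0$ from Corollary 2 with $\eta/2$ in place of $\eta$. Put
$$n_0=d^{c_0C},\qquad L=\ln(8n_0),\qquad\rho=\mu^{1/3}\le n_0^{-2}.$$
Suppose the unit vector $x^\circ$ has margin $\rho$. All three losses are nonnegative and nonincreasing, and satisfy $\phi(L)\le\exp(-L)$. Thus, for large $d$,
$$F(Lx^\circ/\rho)\le\frac1{8n_0}+\frac{\mu^{1/3}L^2}2\le\frac1{4n}.$$
Any $x$ with $F(x)\le\min F+1/(4n)$ then has $\sum_i\phi(\langle a_i,x\rangle)\le1/2<\phi(0)$, so it is a separator.

Since $\rho\le d^{-2}$, we have $\Pi(d,\rho)=\min\{\frac13\sqrt d\log(1/\mu),\,d\}$. Corollary 2 completes the proof. ∎

**The matching upper bounds.** These follow from the cited results, which measure memory in stored numbers.

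1. For every $r\ge1$, [AKZ19] solves a $d$-dimensional linear program exactly in $O(dr)$ passes, storing $n^{1/r}\,\mathrm{poly}(d,\log n)$ numbers. Apply this to (1) with $r=\Theta(\log n)$.

2. Suppose a feasible region lies in a ball of radius $R_1$ and contains a ball of radius $R_0$ with known center. Then [L+23] optimizes a unit linear objective to error $\varepsilon$ in $\tilde O(d^2)$ space and $\tilde O(\sqrt d\log(nR_1^2/(R_0\varepsilon)))$ passes. Apply this to (1) with $\varepsilon=\rho/3$.

3. Put $t=\rho/(4\ln(n+1))$ and
$$f(x)=t\ln\Big(\exp(-\rho/t)+\sum_i\exp(-\langle a_i,x\rangle/t)\Big)+\frac\rho2\|x\|^2.$$
If the margin is $\rho$, then $\min f\le-\rho/4$. If the data are non-separable, then $f\ge0$. The minimizer has norm at most $2$, because $f(0)\le\rho/4$ and $f(x)\ge-\rho+\rho\|x\|^2/2$.

   The function $f$ is smooth and strongly convex. By the softmax lemma of [C+20], its Hessian changes by at most a constant factor on balls of radius $t$. Their accelerated method therefore minimizes it to error $\rho/8$ with $\tilde O(t^{-2/3})$ gradient and Hessian evaluations. Each evaluation takes one pass and $O(d^2)$ numbers.

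For polynomially many rows, $\tilde O(\Pi(d,\rho))$ passes therefore suffice. By Theorem 1, no polynomial amount of memory improves this by a factor $d^\eta$, for any fixed $\eta>0$ and at any margin.
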